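\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Relations between consecutive values of multiplicative functions]{On Linear and Polynomial Relations Between Consecutive Values of Multiplicative Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\ldots,f_k:\N\to\CC$ be multiplicative functions, let $h_1,\ldots,h_k\geq 0$ be distinct integers and let $Q_0,\ldots,Q_k$ be polynomials with $Q_1\cdots Q_k\neq 0$. We show that the set
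$$
\Big\{n\in\N:\ \sum_{j=1}^k Q_j(n)f_j(n+h_j)=Q_0(n),\quad \prod_{j=1}^k f_j(n+h_j)\neq 0\Big\}
$$
has logarithmic density $0$, unless there are integers $N\geq 1$ and $m_1,\ldots,m_k$ such that
$$
\sum_{p:\ f_j(p)^N\neq p^{m_jN}}\frac1p<\infty\qquad(1\leq j\leq k).
$$
This is a positive-density form of the theorems of S\'ark\"ozy, B\'ezivin and Bell--Bruin--Coons on multiplicative solutions of linear recurrences, and it has a converse. For real-valued functions we obtain natural density and treat a wide class of non-linear relations, with an application to modular forms that need not be eigenforms.

Although $k$ is arbitrary, only binary correlation estimates are used. The main new tool is an entropy decrement argument in which the finite alphabet is replaced by a family of algebraic varieties.
\end{abstract}

\maketitle

\section{Introduction}

The values of a multiplicative function at $n+1,\ldots,n+k$ depend on the factorisations of $k$ integers with almost no prime factors in common. One therefore expects a fixed algebraic relation between these values to hold for only a vanishing proportion of $n$. There are two evident exceptions. The function may ignore the factorisation of its argument, as $n\mapsto n^m$ does, or it may take so few values that coincidences are forced, as the M\"obius function does. We prove that for linear relations every exception is built from these two.

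Relations that hold for \emph{all} $n$ are well understood. S\'ark\"ozy \cite{Sar} determined the multiplicative solutions of linear recurrences with constant coefficients. By work of B\'ezivin \cite{Bez} and of Bell, Bruin and Coons \cite{BBC}, a multiplicative solution of a linear recurrence with polynomial coefficients is either eventually zero or of the form $n^m\chi(n)$, with $m\in\Z$ and $\chi$ periodic. Related rigidity theorems for two terms are due to Elliott and Kish \cite{EK} and to Klurman \cite{Klu}.

Much less is known about relations that hold for only a small positive proportion of $n$. Erd\H{o}s, Pomerance and S\'ark\"ozy \cite{EPS} treated $f(n)=f(n+1)$ for several classical functions. Mangerel \cite{Man} proved that the solutions of $f_1(an+b)=Cf_2(cn+d)\neq 0$ have logarithmic density $0$ whenever $\sum_{|f_1(p)|\neq 1}1/p=\infty$. In \cite[Problem 1.4]{ManGap} he asked for the analogous classification for the equation $Af(n+a)=Bf(n)+b$. He conjectured the answer for integer-valued $f$ and $A=B=1$, and proved it under the extra assumption that $p\mid f(p)$ for many primes $p$. We know of no such result for general multiplicative functions and three or more shifts.

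Throughout the paper,
$$
L_j(n)=a_jn+b_j\qquad(1\leq j\leq k)
$$
are forms with integers $a_j\geq 1$, $b_j\geq 0$ and $a_ib_j\neq a_jb_i$ for $i\neq j$. As in \cite{Man}, a set of primes is \emph{sparse} if the sum of its reciprocals converges. We say that a multiplicative function $f$ is \emph{essentially a power} if there are integers $m$ and $N\geq 1$ such that $f(p)^N=p^{mN}$ outside a sparse set, and we call $m$ its \emph{exponent}.

Our main theorem covers linear relations of every length.

\begin{thm}\label{thm:main}
Let $f_1,\ldots,f_k:\N\to\CC$ be multiplicative, and let $Q_0,\ldots,Q_k\in\CC[T]$ with $Q_1\cdots Q_k\neq 0$. Suppose that the set of $n\in\N$ with
\begin{equation}\label{eq:main}
\sum_{j=1}^kQ_j(n)f_j(L_j(n))=Q_0(n),\qquad \prod_{j=1}^kf_j(L_j(n))\neq 0
\end{equation}
does not have logarithmic density $0$. Then each of $f_1,\ldots,f_k$ is essentially a power.
\end{thm}

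\begin{rem}
The non-vanishing condition is needed. If the $f_j$ are supported on squarefree integers, then all $k$ terms vanish on a suitable arithmetic progression.
\end{rem}

\begin{rem}
The exponents $m_j$ can be read off from the relation. By Lemma \ref{lem:sparse} below, there are constants $\kappa_j\neq 0$ such that $\sum_j\kappa_jQ_jL_j^{m_j}=Q_0$ identically.

For $f_1(L_1(n))=Cf_2(L_2(n))$ this forces $m_1=m_2=0$. We thus recover the theorem of \cite{Man} and extend it to functions of modulus $1$. For $Af(n+a)=Bf(n)+b$ it forces $m\in\{0,1\}$. This gives the classification sought in \cite{ManGap}, and in particular the main assertion of Conjecture 1.5 there.
\end{rem}

The conclusion of Theorem \ref{thm:main} cannot be strengthened, because of the following elementary converse.

\begin{prop}\label{prop:conv}
Let $k\geq 2$, and let $f_1,\ldots,f_k:\N\to\CC\setminus\{0\}$ be multiplicative functions, each essentially a power. Then there are non-zero $Q_1,\ldots,Q_k\in\CC[T]$ such that \eqref{eq:main} holds with $Q_0=0$ on a set of positive upper logarithmic density.
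\end{prop}

For real-valued functions we can work with natural density and allow non-linear relations. The Newton polytope of a polynomial is the convex hull of the exponent vectors of its monomials. Call a non-zero $P\in\CC[T,X_1,\ldots,X_k]$ \emph{admissible} if the endpoints of each edge of its Newton polytope differ in at most two of the coordinates corresponding to $X_1,\ldots,X_k$. The admissible polynomials include:
\begin{itemize}
\item all non-zero $P$ when $k\leq 2$;
\item all non-zero $P$ of the form $\sum_jP_j(T,X_j)$;
\item all $P\in\CC[X_1,\ldots,X_k]$ of degree $D$ containing the monomials $1,X_1^D,\ldots,X_k^D$, and hence a generic polynomial of any degree in any number of variables.
\end{itemize}

\begin{thm}\label{thm:poly}
Let $f:\N\to\R$ be multiplicative and let $P$ be admissible. Suppose that the set of $n\in\N$ with
$$
P\big(n,f(L_1(n)),\ldots,f(L_k(n))\big)=0,\qquad \prod_{j=1}^kf(L_j(n))\neq 0
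$$
does not have natural density $0$. Then there is $\sigma\in\mathbb{Q}$, with denominator at most $\max_j\deg_{X_j}P$, such that $|f(p)|=p^\sigma$ outside a sparse set.
\end{thm}

For several functions we have an analogue of the theorem on $S$-unit equations.

\begin{thm}\label{thm:unit}
Let $r\geq 2$. For $1\leq i\leq r$ let
\begin{equation}\label{eq:ui}
u_i(n):=Q_i(n)\prod_{j=1}^kf_{ij}(L_j(n)),
\end{equation}
where $Q_i\in\CC[T]\setminus\{0\}$ and the $f_{ij}:\N\to\R$ are multiplicative. Assume either that $k\leq 2$, or that for each $i$ at most one $f_{ij}$ is not identically $1$. Suppose that the set of $n$ for which $u_1(n)+\cdots+u_r(n)=0$, while no non-empty proper subsum vanishes, does not have natural density $0$. Then for all $i,i',j$ there is $m\in\Z$ such that $|f_{ij}(p)|=p^m|f_{i'j}(p)|$ outside a sparse set.
\end{thm}

Splitting \eqref{eq:main} into minimal vanishing subsums, we see that Theorem \ref{thm:main} holds with natural density when the $f_j$ are real-valued. We also get the following application. Coincidences between two coefficients of Hecke eigenforms were treated in \cite{KM} and \cite{Man}. Here the sequences need not be multiplicative.

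\begin{cor}\label{cor:mod}
Let $\phi_1,\ldots,\phi_k$ be holomorphic modular forms of positive weights for $\mathrm{SL}_2(\Z)$, with Fourier coefficients $a_{\phi_j}(n)$, and let $b\in\CC$. The set of $n$ for which
$$
a_{\phi_1}(n+1)+\cdots+a_{\phi_k}(n+k)=b
$$
and the $k$ summands are not all zero has natural density $0$.
\end{cor}

\begin{rem}
Two questions are left open. We do not obtain natural density in Theorem \ref{thm:main} for complex-valued functions, and we cannot treat inadmissible relations such as $f(n)f(n+2)=f(n+1)^2$. Under the corrected Elliott conjecture \cite{MRT} for $k$ forms, the proof of Proposition \ref{prop:conc} works for $k$ summands. Theorems \ref{thm:poly} and \ref{thm:unit} then hold with no restriction on the shape of the relation.
\end{rem}

\subsection{Proof Ideas}

\subsubsection{Proof strategy towards Theorems \ref{thm:poly} and \ref{thm:unit}}
In a vanishing sum, the largest terms have comparable size. Our hypotheses let us compare them two forms at a time. We apply binary correlation estimates to the functions $|f|^{it}$, following Hal\'asz \cite{Hal}, Ruzsa \cite{Ruz} and Mangerel \cite{Man}. This shows that the ratios of the largest terms are governed by small primes, up to powers of $n$.

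The joint law of these ratios is then an infinite convolution, however many forms are involved. By a variant of L\'evy's continuity theorem, such a law can give positive mass to a hyperplane only if two of the terms essentially differ by a power of $n$.

\subsubsection{Proof strategy towards Theorem \ref{thm:main}}
This argument fails for complex-valued functions, since it would require the joint law of $k$ complex arguments. Instead we make the relation hold on long progressions. Suppose for simplicity that $\sum_jc_jf(n+h_j)=0$ for a positive proportion of $n$. By multiplicativity,
\begin{equation}\label{eq:idea}
\sum_jc_jf(n+h_jp)=0
\end{equation}
for a positive proportion of the multiples $n$ of a large prime $p$.

Tao's entropy decrement argument \cite{Tao} removes a condition $p\mid n$ of this kind for sequences that can be rounded to a finite alphabet. Rounding destroys exact equations. We therefore record, in place of a block of values of $f$, an irreducible variety containing that block. Whenever the variety fails to predict \eqref{eq:idea} we cut it down. The loss of dimension pays for the entropy gained, which B\'ezout's inequality controls. It follows that \eqref{eq:idea} holds for a positive proportion of all pairs $(n,p)$.

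By the multidimensional Szemer\'edi theorem in the primes, \eqref{eq:idea} then holds on large grids of pairs. Taking differences shows that $f$ agrees with a polynomial on many long progressions. So does $|f|^2$, to which Theorem \ref{thm:poly} applies. Finally, a polynomial is determined by its modulus on $\R$ up to a constant and finitely many choices. This leaves a two-term relation, which is within reach of Tao's theorem.

\section{Background on Multiplicative Functions}

We call a subset of $\N$ \emph{large} if it has positive upper natural density, and \emph{log-large} if it has positive upper logarithmic density. Log-large sets are large. In any finite partition of a large (or log-large) set, some part is large (or log-large). For multiplicative $f,g$ we write $f\approx g$ if $f(p)=g(p)$ outside a sparse set.

\subsection{Sparse sets of primes}

\begin{lem}\label{lem:sparse}
Let $f:\N\to\CC$ be multiplicative and let $L(n)=an+b$ with $a\geq 1$, $b\geq 0$.

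\emph{(a)} If $f(L(n))\neq 0$ on a large set, then $\{p:f(p)=0\}$ is sparse.

\emph{(b)} Suppose that $f$ has no zeros and $f^N\approx n^{\sigma N}$, where $N\geq 1$ and $\sigma\in\R$. Then every large (respectively, log-large) set has a large (respectively, log-large) subset on which $f(L(n))/L(n)^\sigma$ is constant.
\end{lem}

\begin{proof}
(a) For every $y$, the support of $f$ has upper density at most $\prod_{p\leq y,\,f(p)=0}(1-1/p+1/p^2)$.

(b) We may assume that $\sigma=0$. Let $S$ be the exceptional set of primes and let $y$ be a large integer. The $n$ for which $L(n)$ is divisible by some $p\in S$ with $p>y$, by some $p^2$ with $p>y$, or by some $p^y$ with $p\leq y$, form a set whose upper density tends to $0$ as $y\to\infty$. On the remaining $n$ the function $f(L(n))^N$ takes finitely many values, and so does $f(L(n))$.
\end{proof}

Replacing every zero value $f(p^\nu)$ by $1$ does not change $f$ on its support. By (a), in proving our theorems we may therefore assume that \emph{all the multiplicative functions have no zeros}.

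\subsection{The pretentious distance}
For multiplicative $f,g$ bounded by $1$, put
$$
\D(f,g;x)^2:=\sum_{p\leq x}\frac{1-\mathrm{Re}(f(p)\overline{g(p)})}{p}.
$$
We use freely the triangle inequality for $\D$, together with the inequality $\D(f_1f_2,g_1g_2;x)\leq\D(f_1,g_1;x)+\D(f_2,g_2;x)$; see \cite[Lem. 3.1]{GS}. The next lemma is \cite[Lem. 2.1]{Man} in a slightly longer range.

\begin{lem}\label{lem:dist}
Let $x$ be large. If $|\tau|\leq 1$ then $\D(1,n^{i\tau};x)^2=\log(1+|\tau|\log x)+O(1)$. If $1\leq|\tau|\leq\exp((\log x)^{6/5})$ then $\D(1,n^{i\tau};x)^2\geq\frac15\log\log x-O(1)$.
\end{lem}

\begin{proof}
Uniformly in $\tau$, we have $\D(1,n^{i\tau};x)^2=\log\log x-\log|\zeta(1+1/\log x+i\tau)|+O(1)$. For $|\tau|\leq 1$ use the pole of $\zeta$. Otherwise use the Vinogradov--Korobov bound $\zeta(\sigma+i\tau)\ll\log^{2/3}(2+|\tau|)$, valid for $\sigma\geq 1$ and $|\tau|\geq 1$ \cite[Ch. 8]{IK}.
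\end{proof}

\subsection{Binary correlations}
In the next two statements $g_1,g_2$ are multiplicative functions bounded by $1$.

\begin{thm}[Tao {\cite[Thm. 1.3]{Tao}}]\label{thm:tao}
For each $\eta>0$ there is $C=C(\eta,L_1,L_2)$ with the following property. If $x\geq C$ and
$$
\Big|\sum_{n\leq x}\frac{g_1(L_1(n))g_2(L_2(n))}{n}\Big|\geq\eta\log x,
$$
then $\D(g_1,\chi n^{i\tau};x)\leq C$ for some Dirichlet character $\chi$ of modulus at most $C$ and some $|\tau|\leq Cx$.
\end{thm}

\begin{thm}[OpenAI {\cite[Sec. 1]{OAI}}]\label{thm:oai}
Suppose that $\inf_{|\tau|\leq x}\D(g_1,\chi n^{i\tau};x)\to\infty$ as $x\to\infty$, for every Dirichlet character $\chi$. Then $\sum_{n\leq x}g_1(L_1(n))g_2(L_2(n))=o(x)$.
\end{thm}

\begin{rem}
Theorem \ref{thm:oai} comes from a recent preprint, and we need it only to obtain natural density. If density is read as logarithmic density throughout Section \ref{sec:arch}, then Theorem \ref{thm:tao} can replace it. That version suffices for Theorem \ref{thm:main}, which thus rests on published results alone.
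\end{rem}

\section{The archimedean argument and the proofs of Theorems \ref{thm:poly} and \ref{thm:unit}}\label{sec:arch}

For a real additive function $g$ put
$$
W_g(x,\lambda):=\sum_{p\leq x}\frac{\min\{1,(g(p)-\lambda\log p)^2\}}{p}.
$$
We call $g$ \emph{finitely distributed} if $W_g(\infty,\lambda)<\infty$ for some $\lambda\in\R$. Such functions form a real vector space containing $\log$.

We will prove two propositions. For logarithmic density the first is implicit in \cite[Sec. 3]{Man}; see \cite{Hil} and \cite{ManSar} for conclusions of the same type.

\begin{prop}\label{prop:conc}
Let $g_1,g_2$ be real additive functions. If $g_1(L_1(n))+g_2(L_2(n))$ is bounded on a large set, then $g_1$ and $g_2$ are finitely distributed.
\end{prop}

\begin{prop}\label{prop:split}
Let $u_1,\ldots,u_r$ be as in \eqref{eq:ui}, with $k$ arbitrary and all $f_{ij}$ positive. Assume the following.
\begin{itemize}
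\item[(H)] If $i,i'$ and $\theta\in\R$ are such that $\theta\log n+\sum_j\log(f_{ij}/f_{i'j})(L_j(n))$ is bounded on a large set, then $\log(f_{ij}/f_{i'j})$ is finitely distributed for every $j$.
\end{itemize}
Call $i$ and $i'$ \emph{linked} if for every $j$ there is $m\in\Z$ with $f_{ij}/f_{i'j}\approx n^m$. If $\sum_iu_i(n)=0$ on a large set, then on a large subset of it the sum of the $u_i(n)$ over each class of linked indices vanishes.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:unit}]
We may assume that $k\geq 2$, by adding a form. Pass to a large set on which every $f_{ij}(L_j(n))$ has constant sign, and absorb the signs into the $Q_i$. We may then assume that the $f_{ij}$ are positive.

For given $i,i'$, at most two $j$ have $f_{ij}\neq f_{i'j}$. Since $\log n=\log L_j(n)+O(1)$, hypothesis (H) follows from Proposition \ref{prop:conc}. No proper subsum vanishes, so Proposition \ref{prop:split} shows that all indices are linked.
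\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Again assume that $k\geq 2$. Put $g:=\log|f|$ and
$$
\xi(n):=\big(\log n,g(L_1(n)),\ldots,g(L_k(n))\big).
$$
For a solution $n$, let $v$ be a vertex of the Newton polytope maximising $\langle v,\xi(n)\rangle$. As $P$ vanishes, some other exponent vector $\beta$ of $P$ has $\langle\beta-v,\xi(n)\rangle=O(1)$. Now $\beta-v$ is a non-zero, non-negative combination of the edge vectors $v'-v$ at $v$, and each of these has $\langle v'-v,\xi(n)\rangle\leq 0$. So $\langle v'-v,\xi(n)\rangle=O(1)$ for some edge, and one edge serves for a large set of $n$.

This edge involves at most two of the $g(L_j(n))$, by admissibility. It involves at least one, since $\log n\to\infty$. By Proposition \ref{prop:conc}, $g$ is finitely distributed.

Write $P=\sum_\alpha Q_\alpha(T)X^\alpha$ and fix the signs as before. Then (H) holds for the terms $\pm Q_\alpha(n)\prod_j|f(L_j(n))|^{\alpha_j}$. A single term has finitely many zeros, so by Proposition \ref{prop:split} two indices $\alpha\neq\alpha'$ are linked. Choosing $j$ with $\alpha_j\neq\alpha'_j$ gives $|f|^{\alpha_j-\alpha'_j}\approx n^m$ with $m\in\Z$.
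\end{proof}

\subsection{Concentration at two linear forms}
We begin with the argument of Hal\'asz and Ruzsa, keeping track of the measure involved. Put $R(x):=\exp((\log x)^{1.15})$.

\begin{lem}\label{lem:HR}
Let $g$ be a real additive function, $C\geq 1$ and $x\geq x_0(C)$. Let $\mc T\subseteq[-1,1]$ be closed, of Lebesgue measure $\mu\geq(\log\log x)^{-1/4}$. Suppose that for each $t\in\mc T$ there is $|\tau|\leq R(x)$ with $\D(e^{itg},n^{i\tau};x)\leq C$. Then $W_g(x,\lambda)\ll_C\mu^{-2}$ for some $|\lambda|\leq R(x)^2$.
\end{lem}

\begin{proof}
We use two lemmas of Ruzsa \cite{Ruz}, as stated in \cite[Lem. 3.5 and 3.6]{Man}.
\begin{itemize}
\item[(i)] If a symmetric subset of $[-1,1]$ contains $0$ and has measure at least $\mu$, then its $\ell$-fold sumset contains $[-1,1]$ for $\ell=\lceil 12/\mu\rceil$.
\item[(ii)] If $\phi$ is bounded and $|\phi(t+t')-\phi(t)-\phi(t')|\leq K$ whenever $t,t',t+t'\in[-1,1]$, then $|\phi(t)-\phi(1)t|\leq 3K$ on $[-1,1]$.
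\end{itemize}
Apply (i) to $\mc T\cup(-\mc T)\cup\{0\}$. For every $t\in[-1,1]$ we get $|\tau(t)|\leq\ell R(x)$ with $\D(e^{itg},n^{i\tau(t)};x)\leq\ell C$. If $\Delta=\tau(t+t')-\tau(t)-\tau(t')$, then
$$
\D(1,n^{i\Delta};x)^2\leq 9\ell^2C^2\ll_C\sqrt{\log\log x}.
$$
By Lemma \ref{lem:dist}, $|\Delta|\leq K/\log x$ with $K=\exp(O_C(\mu^{-2}))$. Put $\lambda:=\tau(1)$. By (ii), $|\tau(t)-\lambda t|\leq 3K/\log x\leq 1$. Lemma \ref{lem:dist} now gives $\D(e^{itg},n^{i\lambda t};x)^2\ll_C\mu^{-2}$ for all $t\in[-1,1]$. Integrate over $t$ and use $1-(\sin y)/y\gg\min\{1,y^2\}$.
\end{proof}

Theorem \ref{thm:oai} will show that many of the functions $e^{itg}$ are pretentious at infinitely many scales, but these scales may depend on $t$. We get around this with the Borel--Cantelli lemma.

\begin{proof}[Proof of Proposition \ref{prop:conc}]
By symmetry it suffices to treat $g_1$. After rescaling, $G(n):=g_1(L_1(n))+g_2(L_2(n))$ satisfies $|G(n)|\leq 1$ on a large set. We have
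$$
\int_{-1}^1(1-|t|)e^{ity}\,dt=\Big(\frac{\sin(y/2)}{y/2}\Big)^2\geq\tfrac12 1_{|y|\leq 1}.
$$
So Fatou's lemma shows that $\limsup_{x\to\infty}|x^{-1}\sum_{n\leq x}e^{itG(n)}|>0$ for a set of $t\in[-1,1]$ of positive measure.

For these $t$ the hypothesis of Theorem \ref{thm:oai} fails for $e^{itg_1}$. By countability, one character $\chi$ and one bound for the distance serve for a set of $t$ of positive outer measure. Let $N$ be the order of $\chi$ and put $g:=Ng_1$. Taking $N$-th powers, we find $C\geq 1$ and a set $\mc T$ of positive outer measure such that, for each $t\in\mc T$, the conditions
\begin{equation}\label{eq:witness}
\D(e^{itg},n^{i\tau};x)\leq C,\qquad|\tau|\leq x^2
\end{equation}
have solutions $(x,\tau)$ with $x$ arbitrarily large.

Let $\kappa:=1.1$ and $x_J:=\exp\exp(\kappa^J)$. Let $\mu_J$ be the measure of the closed set
$$
\mc T_J:=\{t\in[-1,1]:\D(e^{itg},n^{i\tau};x_J)\leq C\text{ for some }x_J^2\leq|\tau|\leq x_{J+1}^2\}.
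$$
We claim that $\sum_J\mu_J<\infty$. It is enough to consider those large $J$ with $\mu_J\geq\kappa^{-J/4}$, which we call \emph{heavy}. For heavy $J$, Lemma \ref{lem:HR} gives $|\lambda_J|\leq R(x_J)^2\leq x_{J+2}/2$ with
$$
W_g(x_J,\lambda_J)\ll\mu_J^{-2}\leq\kappa^{J/2}.
$$
Take $t\in\mc T_J$ and a corresponding $\tau$. Since $\D(e^{itg},n^{it\lambda_J};x_J)^2\leq 2W_g(x_J,\lambda_J)$, we have $\D(1,n^{i(\tau-t\lambda_J)};x_J)^2\ll\kappa^{J/2}$. By Lemma \ref{lem:dist}, $|\tau-t\lambda_J|\leq 1$, and hence $|\lambda_J|\geq x_J$.

If $J$ and $J'\geq J+2$ are both heavy, it follows that $|\lambda_{J'}-\lambda_J|\geq 3$. So at every prime $p$, one of $|g(p)-\lambda_J\log p|$ and $|g(p)-\lambda_{J'}\log p|$ is at least $1$. Therefore
$$
\mu_{J'}^{-2}\gg W_g(x_J,\lambda_{J'})\geq\sum_{p\leq x_J}\frac1p-W_g(x_J,\lambda_J)\gg\kappa^J.
$$
Listing the heavy indices as $J_1<J_2<\cdots$, we get $\mu_{J_{s+2}}\ll\kappa^{-J_s/2}$. This proves the claim.

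If \eqref{eq:witness} has solutions with $|\tau|$ arbitrarily large, then $t$ lies in infinitely many $\mc T_J$. By the Borel--Cantelli lemma such $t$ form a null set. As $\D$ increases with $x$, there is consequently an $M$ for which the closed set
$$
\Big\{t\in[-1,1]:\min_{|\tau|\leq M}\D(e^{itg},n^{i\tau};x)\leq C\text{ for all }x\Big\}
$$
has positive measure. By Lemma \ref{lem:HR}, for all large $x$ there is $\lambda_x$ with $W_g(x,\lambda_x)\ll 1$. The $\lambda_x$ are bounded, because $W_g(y,\lambda)\to\sum_{p\leq y}1/p$ as $|\lambda|\to\infty$ for each fixed $y$. Any limit point $\lambda$ as $x\to\infty$ satisfies $W_g(y,\lambda)\ll 1$ for all $y$.
\end{proof}

\subsection{Limit laws and linear subspaces}
For $y\in\R^r$ write $e^y:=(e^{y_1},\ldots,e^{y_r})$. This vector acts on $\CC^r$ by coordinatewise multiplication.

\begin{lem}\label{lem:law}
For $i\leq r$ and $j\leq k$ let $g_{ij}$ be real additive functions with $W_{g_{ij}}(\infty,0)<\infty$. Put $G(n):=\big(\sum_jg_{ij}(L_j(n))\big)_{i\leq r}$.

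\emph{(a)} There are vectors $A(x)=O(\log\log x)$ such that, for $n\leq x$ chosen uniformly, $G(n)-A(x)$ converges in law to a random vector $Y$.

\emph{(b)} Suppose that for all $i\neq i'$ there is $j$ such that $\{p:g_{ij}(p)\neq g_{i'j}(p)\}$ is not sparse. Then $\Pr(e^Y\in U)=0$ for every proper linear subspace $U$ of $\CC^r$.
\end{lem}

\begin{proof}
(a) This is the usual Erd\H{o}s--Wintner argument. Let $\omega_p$ be independent Haar-random elements of the $p$-adic integers, and put $g^*_{ij}(p):=g_{ij}(p)1_{|g_{ij}(p)|\leq 1}$. Define
$$
\xi_p:=\Big(\sum_jg_{ij}\big(p^{v_p(L_j(\omega_p))}\big)\Big)_{i\leq r},\qquad z_p:=\frac1p\Big(\sum_jg^*_{ij}(p)\Big)_{i\leq r},\qquad A(x):=\sum_{p\leq x}z_p.
$$
For large $p$ the events $p\mid L_j(\omega_p)$ are disjoint and have probability $1/p$. Outside events of summable probability, $\xi_p$ equals $(\sum_jg^*_{ij}(p)1_{p\mid L_j(\omega_p)})_i$. These vectors have means $z_p$ and summable variances. So $Y:=\sum_p(\xi_p-z_p)$ converges almost surely.

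For fixed $y$, the contribution of the primes $p\leq y$ to $G(n)$ converges in law to $\sum_{p\leq y}\xi_p$. Discard those $n$ for which some $L_j(n)$ is divisible by the square of a prime $p>y$, or by a prime $p>y$ with $\max_i|g_{ij}(p)|>1$. Their upper density tends to $0$ as $y\to\infty$. For the other $n$, the Tur\'an--Kubilius inequality shows that the contribution of the primes $p>y$ differs from $A(x)-A(y)$ by an amount of mean square
$$
\ll\sum_{i,j}\sum_{p>y}\frac{g^*_{ij}(p)^2}{p}+o(1).
$$
Letting $y\to\infty$ proves (a).

(b) Suppose not, and choose $U$ of least dimension with $\Pr(e^Y\in U)>0$. Write $Y=S+Y'$, where $S:=\sum_{p\leq y}(\xi_p-z_p)$ is discrete and independent of $Y'$. Conditioning on an atom of $S$ shows that $e^{Y'}$ also gives no mass to any subspace of dimension less than $\dim U$. So the events $e^{Y'}\in U'$, for distinct $U'$ of dimension $\dim U$, are almost surely disjoint. Hence
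\begin{equation}\label{eq:levy}
\Pr(e^Y\in U)=\sum_{U'}\Pr(e^{-S}U=U')\Pr(e^{Y'}\in U')\leq\sup_{U'}\Pr(e^{-S}U=U').
\end{equation}

Choose a non-zero linear form vanishing on $U$, with minimal support. As $U$ contains a vector with no zero coordinate, this support contains two indices $i\neq i'$. By minimality, a diagonal matrix preserving $U$ multiplies the form by a scalar, so its entries at $i$ and $i'$ agree. Thus $e^{-S}U$ determines $S_i-S_{i'}$.

Put $\eta_p:=\xi_{p,i}-\xi_{p,i'}$. For all large $p$ in a set that is not sparse, $\Pr(\eta_p\neq 0)$ lies between $1/(2p)$ and $k/p$. By the Kolmogorov--Rogozin inequality \cite{Rog},
$$
\sup_c\Pr(S_i-S_{i'}=c)\ll\Big(\sum_{p\leq y}\big(1-\max_c\Pr(\eta_p=c)\big)\Big)^{-1/2}.
$$
The right-hand side tends to $0$ as $y\to\infty$, contradicting \eqref{eq:levy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Call $i$ and $i'$ \emph{equivalent} if for every $j$ there is $\sigma\in\R$ with $f_{ij}/f_{i'j}\approx n^\sigma$. Choose a representative $i_0$ of each equivalence class. By Lemma \ref{lem:sparse}(b) we may pass to a large set $B$ on which, for every $i$ equivalent to $i_0$,
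$$
u_i(n)=\phi_i(n)\prod_jf_{i_0j}(L_j(n)),\qquad\phi_i(t):=\kappa_iQ_i(t)\prod_jL_j(t)^{\sigma_{ij}},
$$
with constants $\kappa_i>0$ and $\sigma_{ij}\in\R$. Let $\Phi_{i_0}$ be the sum of the $\phi_i$ over the class of $i_0$.

It suffices to show that every $\Phi_{i_0}$ vanishes identically. Indeed, continuation along a loop winding $\nu_j$ times about $-b_j/a_j$ multiplies $\phi_i$ by $\exp(2\pi\sqrt{-1}\sum_j\nu_j\sigma_{ij})$. Distinct characters of $\Z^k$ are linearly independent. So the identity $\Phi_{i_0}=0$ splits according to the value of $(\sigma_{ij})_j$ modulo $\Z^k$, that is, into classes of linked indices.

Suppose then that the set $\mc R$ of representatives $i$ with $\Phi_i\not\equiv 0$ is non-empty. Each $\Phi_i$ is a finite sum of real powers of $t$ multiplied by convergent power series in $1/t$. So for $i\in\mc R$ it is asymptotic to a non-zero constant times a real power of $t$. Put $v_i(n):=\Phi_i(n)\prod_jf_{ij}(L_j(n))$, so that $\sum_{i\in\mc R}v_i=0$ on $B$.

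Choose $I\subseteq\mc R$ of maximal size such that, on some large $B'\subseteq B$, we have $|v_i|\gg\max_{i'\in\mc R}|v_{i'}|$ for all $i\in I$. The set $I$ is non-empty; say $1\in I$. By maximality, for $i\in\mc R\setminus I$ and $\e>0$ the set $\{n\in B':|v_i(n)|\geq\e|v_1(n)|\}$ has density $0$. By a diagonal argument we may delete a set of density $0$ from $B'$ so that
\begin{equation}\label{eq:top}
\sum_{i\in I}\frac{v_i(n)}{v_1(n)}\to 0\qquad(n\to\infty,\ n\in B').
\end{equation}

By (H), for $i\in I$ we can write $\log(f_{ij}/f_{1j})=\lambda_{ij}\log+g_{ij}$ with $W_{g_{ij}}(\infty,0)<\infty$. The indices in $I$ are pairwise inequivalent, so both parts of Lemma \ref{lem:law} apply. In its notation,
$$
v_i(n)/v_1(n)=(c_i+o(1))\,n^{\theta_i}e^{G_i(n)}
$$
for some $c_i\neq 0$ and $\theta_i\in\R$.

Take $\delta>0$ and a sequence of $x\to\infty$ with $|B'\cap[\delta x,x]|\geq\delta x$. By tightness, each of these sets contains an $n$ with $G(n)-A(x)=O(1)$. As $|v_i|\asymp|v_1|$ on $B'$, this gives $\theta_i\log x+A_i(x)=O(1)$. So every $\theta_i$ is $0$, and along a subsequence $A(x)$ tends to a limit $\alpha$.

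Along this subsequence $G(n)$ converges in law to $\alpha+Y$. By \eqref{eq:top}, for every $\e>0$ we have $\Pr(|\sum_{i\in I}c_ie^{\alpha_i+Y_i}|\leq\e)\geq\delta$. Letting $\e\to 0$ contradicts Lemma \ref{lem:law}(b).
\end{proof}

\section{Relations on grids and the proof of Theorem \ref{thm:main}}

Given $Q_0,\ldots,Q_k$ of degree at most $D$, put $Q_j^*(x,y):=y^DQ_j(x/y)$. The heart of the proof is the following proposition.

\begin{prop}\label{prop:grid}
Assume the hypotheses of Theorem \ref{thm:main}, and that the $f_j$ have no zeros. For every $M\geq 1$ there are an integer $r\geq 1$, primes $p_t=p_0+rt$ $(|t|\leq M)$ and a log-large set $B$ such that
\begin{equation}\label{eq:grid}
\sum_{j=1}^k\frac{Q_j^*(n+rs,p_t)}{f_j(p_t)}\,f_j\big(a_j(n+rs)+b_jp_t\big)=Q_0^*(n+rs,p_t)
\end{equation}
for all $n\in B$ and all integers $|s|,|t|\leq M$.
\end{prop}

We also need the simplest case of the theorem.

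\begin{lem}\label{lem:two}
Let $u:\N\to\CC\setminus\{0\}$ be multiplicative, $R\in\N$ and $c\neq 0$. If $u(n+R)=cu(n)$ on a log-large set, then $u^N\approx 1$ for some $N\geq 1$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: reduction to a single function.}
Put $a:=a_1\cdots a_k$ and $\eta_j:=ab_j/a_j$. The $\eta_j$ are distinct integers. Let $G:=\max_{i,j}(\eta_i-\eta_j)^2$, and apply Proposition \ref{prop:grid} with $M$ large in terms of the forms. For $n\in B$ define
$$
w_j(v):=f_j\big(a_j(n+r(v+\eta_j^2))+b_jp_0\big).
$$
With $s=v-\eta_i^2$ and $t=2a\eta_i$, equation \eqref{eq:grid} is a linear relation between $1$ and the $k$ numbers
$$
w_j\big(v-(\eta_i-\eta_j)^2\big)\qquad(1\leq j\leq k).
$$
The coefficients of these $k$ numbers are non-zero polynomials in $n$. For large $n$, the relation therefore expresses $w_i(v)$ in terms of $1$ and values $w_j(v')$ with $v-G\leq v'<v$.

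By induction, every $w_i(v)$ with $0\leq v\leq kG+1$ is a linear combination of $1$ and the $kG$ values $w_j(v')$ with $-G\leq v'<0$. The coefficients are fixed rational functions of $n$. Any $kG+2$ vectors in $\CC(T)^{kG+1}$ are dependent. So for each $i$ there are polynomials $R_v$, not all zero, with $\sum_{v=0}^{kG+1}R_v(n)w_i(v)=0$ for all large $n\in B$.

After an affine change of variable and a renaming of the data, we are reduced to the following claim. If $f$ has no zeros and
\begin{equation}\label{eq:single}
\sum_{j=1}^kQ_j(n)f(n+h_j)=0
\end{equation}
on a log-large set, where $0=h_1<\cdots<h_k$ and all $Q_j\neq 0$, then $f$ is essentially a power. Necessarily $k\geq 2$ here.

\medskip
\emph{Step 2: polynomial behaviour on progressions.}
Let $\nu$ be the order of vanishing of $Q_1$ at $0$. Put $F(n):=n^\nu f(n)$ and $J:=(k-1)(D+1)$. We show the following.
\begin{itemize}
\item[$(*)$] For every $\ell\geq 1$ there are $R\in\N$ and a log-large set of $n$ such that $F(n+iR)=P_n(i)$ for $0\leq i\leq\ell$, where $P_n\in\CC[T]$ has degree less than $J$.
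\end{itemize}
Let $h:=h_2\cdots h_k$, and apply Proposition \ref{prop:grid} to \eqref{eq:single} with $M=(\ell+J)h+D$. For $n\in B$ and $|s|,|t|\leq M$ we get
\begin{equation}\label{eq:web}
\sum_{j=1}^kQ_j^*(n+rs,p_0+rt)\,f\big(n+h_jp_0+r(s+h_jt)\big)=0.
\end{equation}
We use the classical method of differencing. For $j\geq 2$ put
$$
\partial_j\Phi(s,t):=\Phi(s+h,t-h/h_j)-\Phi(s,t).
$$
This shift fixes $s+h_jt$, so $\partial_j^{D+1}$ annihilates the $j$-th term of \eqref{eq:web}. The operators commute, and hence
$$
\partial_2^{D+1}\cdots\partial_k^{D+1}\big[Q_1^*(n+rs,p_0+rt)f(n+rs)\big]=0\qquad(0\leq s\leq\ell h,\ 0\leq t\leq D).
$$
For fixed $s$ the left-hand side is a polynomial in $t$ of degree at most $D-\nu$, so it is the zero polynomial. Its coefficient of $t^{D-\nu}$ is a non-zero constant times the $J$-th difference of $F$ at $n+rs$, with step $R:=rh$. Taking $s=0,h,\ldots,\ell h$ gives $(*)$.

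\medskip
\emph{Step 3: recovering $F$ from $|F|$.}
Apply $(*)$ with $\ell=2J-1$. Write $\overline{P}_n$ for $P_n$ with conjugated coefficients. Since $P_n\overline{P}_n$ has degree at most $2J-2$,
$$
\sum_{i=0}^{2J-1}(-1)^i\binom{2J-1}{i}|F(n+iR)|^2=0
$$
on a log-large set. By Theorem \ref{thm:poly}, $|F|^2\approx n^\sigma$ for some $\sigma\in\Z$.

Now apply $(*)$ with $\ell=2J+|\sigma|$, and set
$$
K_n(T):=P_n(T)\overline{P}_n(T)(n+TR)^{-\sigma}.
$$
By Lemma \ref{lem:sparse}(b) we may pass to a log-large set on which $K_n(0),\ldots,K_n(\ell)$ do not depend on $n$. The difference of two of the $K_n$ has a numerator of degree at most $2J-2+|\sigma|$. So all these $K_n$ equal one non-zero rational function $K$.

For large $n$, the real point $-n/R$ is neither a zero nor a pole of $K$. Hence $\sigma=2m$, where $m$ is the order of $P_n$ at that point. Every other root of $P_n$ is a zero of $K$. Thus
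$$
P_n(T)=\theta_n(n+TR)^mP^\dagger(T),
$$
where $\theta_n\neq 0$ and $P^\dagger$ is monic and belongs to a fixed finite set. On a log-large subset $P^\dagger$ is fixed. There the multiplicative function $u(n):=F(n)/n^m$ satisfies $u(n+R)/u(n)=P^\dagger(1)/P^\dagger(0)$. By Lemma \ref{lem:two}, $f$ is essentially a power, with exponent $m-\nu$.
\end{proof}

\subsection{An algebraic entropy decrement}
Let $\PP$ be a finitely additive, translation invariant probability measure defined on all subsets of $\N$. We regard functions on $\N$ with finitely many values as random variables, and write $\E$ and $\HH$ for expectation and Shannon entropy. The residues of $n$ modulo distinct primes are uniform and independent.

The following result makes no use of multiplicativity. Its proof follows the scheme of Tao \cite{Tao}, in the conditional form of Tao and Ter\"av\"ainen \cite{TT}. The new feature is the use of varieties, and of their degrees and dimensions in the quantity that decreases.

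\begin{prop}\label{prop:dec}
Let $d,D,K\in\N$ and let $z:\N\to\CC^d$ be any function. For each prime $p$ let $\Pi_p$ be a polynomial on $(\CC^d)^{Kp}$ of degree at most $D$, and put
$$
E_p:=\{n\in\N:\Pi_p(z(n),z(n+1),\ldots,z(n+Kp-1))=0\}.
$$
Then for every $\e\in(0,1)$, the set of primes with
\begin{equation}\label{eq:bad}
\PP(E_p)\leq p\,\PP(E_p\cap p\N)-\e
\end{equation}
is sparse.
\end{prop}

\begin{proof}
We use two facts about irreducible affine varieties over $\CC$ \cite{Hei}. First, a product $Z\times Z'$ is irreducible of degree $\deg Z\cdot\deg Z'$. Second, by B\'ezout's inequality, the components of the intersection of $Z$ with a hypersurface of degree at most $D$ have degrees summing to at most $D\deg Z$. We also use Jensen's inequality in the form
\begin{equation}\label{eq:jensen}
\sum_i\rho_i\log(d_i/\rho_i)\leq\log\sum_id_i,
\end{equation}
for a probability vector $(\rho_i)$ and positive numbers $d_i$.

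For $l\geq 0$ put $H_l:=(K+1)2^{l+1}$ and $y_l(n):=(z(n+h))_{0\leq h<H_l}$. A \emph{cover of level $l$} is a map $n\mapsto Z(n)$ with finitely many values, where $Z(n)$ is an irreducible subvariety of $(\CC^d)^{H_l}$ containing $y_l(n)$. For a finite set $S$ of primes let $W_S(n):=(n\bmod p)_{p\in S}$. Put $\Lambda:=1+\log(4D/\e^2)$ and
$$
\Psi(Z,S):=\HH(Z\mid W_S)+\E\log\deg Z+\Lambda\,\E\dim Z\ \geq 0.
$$
We describe two operations on covers.

\medskip
\emph{Doubling.} If $Z$ is a cover of level $l$, then $Z'(n):=Z(n)\times Z(n+H_l)$ is a cover of level $l+1$. The variables $W_S(n)$ and $W_S(n+H_l)$ determine each other. So translation invariance and subadditivity of entropy give
\begin{equation}\label{eq:double}
\Psi(Z',S)\leq 2\Psi(Z,S).
\end{equation}

\medskip
\emph{Cutting.} Let $Z$ be a cover of level $l$, and let $p\in(2^l,2^{l+1}]$ be a prime outside $S$ satisfying \eqref{eq:bad}. We construct a cover $Z^*$ of level $l$ with
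\begin{equation}\label{eq:cut}
\Psi(Z^*,S\cup\{p\})\leq\Psi(Z,S)-\e^2/4.
\end{equation}
For $0\leq h<p$ let $V_h\subseteq(\CC^d)^{H_l}$ be the zero set of $\Pi_p$ applied to the blocks $h,\ldots,h+Kp-1$. Thus $y_l(n)\in V_h$ if and only if $n+h\in E_p$. Let $h(n)\in[0,p)$ satisfy $p\mid n+h(n)$, and put
$$
\mc C:=\{n:n+h(n)\in E_p,\ Z(n)\not\subseteq V_{h(n)}\},\qquad\rho:=\PP(\mc C).
$$
For $n\in\mc C$ let $Z^*(n)$ be a component of $Z(n)\cap V_{h(n)}$ containing $y_l(n)$. For other $n$ let $Z^*(n):=Z(n)$. Then $Z^*$ is a cover, and $\E\dim Z^*\leq\E\dim Z-\rho$.

Put $I:=\HH(Z\mid W_S)-\HH(Z\mid W_{S\cup\{p\}})$. By the chain rule,
$$
\HH(Z^*\mid W_{S\cup\{p\}})\leq\HH(Z\mid W_S)-I+\HH(1_{\mc C})+\HH(Z^*\mid Z,h,1_{\mc C}).
$$
Given $Z$, $h$ and the event $\mc C$, the possible values of $Z^*$ have total degree at most $D\deg Z$. So \eqref{eq:jensen} gives
$$
\HH(Z^*\mid Z,h,1_{\mc C})+\E\log\deg Z^*\leq\E\log\deg Z+\rho\log D.
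$$
With the weights $1$ and $\e^2/4$, it also gives $\HH(1_{\mc C})\leq\rho\log(4/\e^2)+\e^2/4$. Adding these bounds, we obtain
\begin{equation}\label{eq:drop}
\Psi(Z^*,S\cup\{p\})\leq\Psi(Z,S)-I-\rho+\e^2/4.
\end{equation}

Since $h(n)$ is independent of $W_S$, its mutual information with $Z$ is at most $I$. By Pinsker's inequality, their joint law is within $\sqrt{I/2}$ of the product law in total variation. Therefore
\begin{align*}
p\,\PP(E_p\cap p\N)=\PP(n+h(n)\in E_p)&\leq\rho+\PP(Z(n)\subseteq V_{h(n)})\\
&\leq\rho+\sqrt{I/2}+\frac1p\sum_{0\leq h<p}\PP(Z(n)\subseteq V_h)\\
&\leq\rho+\sqrt{I/2}+\PP(E_p).
\end{align*}
The last step holds because $Z(n)\subseteq V_h$ implies $n+h\in E_p$. By \eqref{eq:bad}, $\rho+\sqrt{I/2}\geq\e$, whence $\rho+I\geq\e^2/2$. Together with \eqref{eq:drop}, this proves \eqref{eq:cut}.

\medskip
\emph{Iteration.} Start at level $0$, with $Z$ the whole space and $S=\emptyset$. At level $l$, cut in turn at each of the $N_l$ primes in $(2^l,2^{l+1}]$ satisfying \eqref{eq:bad}, and then double. If $\Psi_l$ is the value of $\Psi$ on entering level $l$, then
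$$
0\leq\Psi_{l+1}\leq 2(\Psi_l-\e^2N_l/4)
$$
by \eqref{eq:double} and \eqref{eq:cut}. Hence $\sum_lN_l2^{-l}\leq 4\Psi_0/\e^2<\infty$.
\end{proof}

We combine this with the following theorem of Cook, Magyar and Titichetrakun \cite{CMT} and of Tao and Ziegler \cite{TZ}, in the form proved by Fox and Zhao \cite{FZ}.

\begin{thm}\label{thm:sz}
Let $\eta>0$, let $V\subset\Z^2$ be finite and let $y\geq y_0(\eta,V)$. Every set of at least $\eta\pi(y)^2$ pairs of primes up to $y$ contains $\mathbf a+rV$ for some $\mathbf a\in\Z^2$ and $r\in\N$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:grid}]
Let $A$ be the set of solutions of \eqref{eq:main}, with upper logarithmic density $\delta>0$ attained along $x_1<x_2<\cdots$. Define $\PP(E)$ as the limit of $(\log x_\nu)^{-1}\sum_{n\leq x_\nu,\,n\in E}1/n$ along a fixed non-principal ultrafilter. Then $\PP$ is finitely additive and translation invariant, $\PP(A)=\delta$, and $\PP(pE)=\PP(E)/p$. Sets of positive measure are log-large.

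Let $E_p$ be the set of $n$ with
$$
\sum_{j=1}^k\frac{Q_j^*(n,p)}{f_j(p)}f_j(a_jn+b_jp)=Q_0^*(n,p).
$$
Let $z(n)$ have as its coordinates $n$ and the numbers $f_j(a_jn+c)$, for $j\leq k$ and $0\leq c<a_j$. Then $E_p$ has the form required in Proposition \ref{prop:dec}, with $K=1+\max_jb_j$ and degree at most $D+1$.

If $n\in A$ and $p\nmid\prod_jL_j(n)$, then $pn\in E_p$ by multiplicativity. So $p\,\PP(E_p\cap p\N)\geq\delta-k/p$ for large $p$. By Proposition \ref{prop:dec}, $\PP(E_p)\geq\delta/2$ outside a sparse set. In particular, there are arbitrarily large $y$ for which this holds for at least half of the primes up to $y$.

Fix such a $y$, large in terms of $\delta$ and $M$. Let $S(n)$ be the set of pairs of primes $q,p\leq y$ with $n+q\in E_p$. By translation invariance $\E|S(n)|\geq\delta\pi(y)^2/4$. So $|S(n)|\geq\delta\pi(y)^2/8$ on a set of positive measure. For each such $n$, Theorem \ref{thm:sz} gives $q_0,p_0,r$ with $(q_0+rs,p_0+rt)\in S(n)$ for all $|s|,|t|\leq M$. There are finitely many possible triples, so one of them serves for a set of $n$ of positive measure. Translating this set by $q_0$ gives $B$.
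\end{proof}

\subsection{The two-term relation}
We adapt the projection method of \cite{Man,ManGap}, using all characters of the group of values.

\begin{proof}[Proof of Lemma \ref{lem:two}]
Let $\Gamma\subset\CC^\times$ be the countable group generated by the values of $u$, with the discrete topology. It contains $c$. Give the compact dual $\widehat\Gamma$ its Haar probability measure. By orthogonality, there are $\delta\in(0,1)$ and arbitrarily large $x$ such that
$$
\int_{\widehat\Gamma}\Big|\frac1{\log x}\sum_{n\leq x}\frac{\gamma(u(n+R))\overline{\gamma(u(n))}}{n}\Big|\,d\gamma\geq\delta.
$$
Fix such an $x$. Implied constants below depend only on $\delta$ and $R$. The set $\mc T$ on which the integrand is at least $\delta/2$ is closed and symmetric, contains the identity, and has measure at least $\delta/3$. Apply Theorem \ref{thm:tao}, and raise to a power to remove the Dirichlet character. We get $N_1=N_1(\delta,R)$ such that each $\gamma\in\mc T$ satisfies
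\begin{equation}\label{eq:gamma}
\D(\gamma\circ u^{N_1},n^{i\tau(\gamma)};x)\ll 1\quad\text{for some }\tau(\gamma)\ll x.
\end{equation}

Let $\mc H$ be the subgroup generated by $\mc T$. In a shortest word representing an element of $\mc H$, the initial segments of lengths $0,3,6,\ldots$ give disjoint translates of $\mc T$. So every element of $\mc H$ is a product of at most $9/\delta$ elements of $\mc T$. Consequently \eqref{eq:gamma} holds for all $\gamma\in\mc H$, and $\mc H$ is closed, of index at most $3/\delta$.

By the triangle inequality and Lemma \ref{lem:dist}, $|\tau(\gamma^2)-2\tau(\gamma)|\ll 1/\log x$ on $\mc H$. Taking suprema gives $\sup_{\mc H}|\tau|\ll 1/\log x$, so we may take $\tau(\gamma)=0$ in \eqref{eq:gamma}. With $N:=N_1\lceil 3/\delta\rceil!$, it follows that $\D(\gamma\circ u^N,1;x)^2\ll 1$ for every $\gamma\in\widehat\Gamma$. Integrating over $\gamma$, we find
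$$
\sum_{\substack{p\leq x\\ u(p)^N\neq 1}}\frac1p\ll 1.
$$
Neither $N$ nor the bound depends on $x$, and the lemma follows.
\end{proof}

\section{Proof of the Converse Result}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
By Lemma \ref{lem:sparse}(b) there is a log-large set on which $f_j(L_j(n))=\kappa_jL_j(n)^{m_j}$ for all $j$, with constants $\kappa_j\neq 0$ and $m_j\in\Z$. Choose non-zero $c_1,\ldots,c_k$ with sum $0$, and take
$$
Q_j:=c_j\kappa_j^{-1}L_j^{-m_j}\prod_{i=1}^kL_i^{|m_i|}.
$$
These are non-zero polynomials, and \eqref{eq:main} holds on that set with $Q_0=0$.
\end{proof}

\section{Proof of Corollary \ref{cor:mod}}

A non-zero modular form of positive weight $w$ for $\mathrm{SL}_2(\Z)$ has $w$ even. Its coefficients at $n\geq 1$ are a linear combination of $\sigma_{w-1}(n)$ and the coefficients of the normalised cuspidal eigenforms of weight $w$. All of these functions are real-valued and multiplicative.

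Expand each $a_{\phi_j}(n+j)$ in this way, and treat $-b$ as one more term. For a solution $n$, discard the terms that vanish and split the others into minimal vanishing subsums. The $a_{\phi_j}(n+j)$ are not all zero. So some subsum contains both a multiple of one of our multiplicative functions $f(n+j)$ and a term not involving the shift $j$. If the solutions form a large set, then the same subsum occurs on a large set. Theorem \ref{thm:unit} then gives $|f(p)|=p^m$ outside a sparse set, with $m\in\Z$.

This is false for $f=\sigma_{w-1}$, since $p^{w-1}+1$ is not a power of $p$. If $f$ comes from a cuspidal eigenform, Deligne's bound $|f(p)|\leq 2p^{(w-1)/2}$ forces $m\leq w/2-1$. Using the same bound on the sparse set, we obtain $\sum_pf(p)^2p^{-w}<\infty$. But the prime number theorem for the Rankin--Selberg $L$-function gives $\sum_{p\leq x}f(p)^2p^{1-w}\log p\sim x$ (see \cite[Sec. 5]{Man}), so this series diverges. This contradiction proves the corollary. \qed

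\end{document}
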